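\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\tp}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Fin}{\mathrm{Fin}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title{Modularity of quantum Harish-Chandra bimodules\\ and Langlands duality of quantum conjugacy classes}
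\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a simple Lie algebra with lacing number $d$, and let $q=e^{\pi i\tau}$ with $\mathrm{Im}\,\tau>0$. We prove that holomorphic Harish-Chandra bimodules over $U_q(\g)$ are invariant, up to Morita equivalence, under the $S$-duality group generated by $\tau\mapsto\tau+1$ and $(\g,\tau)\mapsto(\g^\vee,-1/d\tau)$, and that no other pairs $(\g,\tau)$ are equivalent. The proof compares them with Soergel sheaves on an abelian variety. The duality matches the invariant ideals of the two quantized function algebras, and it exchanges quantized semisimple conjugacy classes with quantized unipotent ones. The classes $G_2/SL_3$ and $G_2/SO_4$ are dual to the nilpotent orbits of dimensions $6$ and $8$.
\end{abstract}

{\small \underline{Mathematics Subject Classifications}: 17B37, 20G42, 22E57, 81R50.}

{\small \underline{Key words}: Quantum groups, conjugacy classes, Harish-Chandra bimodules, $S$-duality}

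\tableofcontents

\section{Introduction}

Conjugacy classes of a simple complex group $G$ are among the basic homogeneous spaces of quantum group theory. Their equivariant quantizations are quotients of the reflection equation algebra $\C_q[G]$. For semisimple classes they have been constructed from highest weight modules, see \cite{M} for classical groups and \cite{BMO} for $G_2$. The most puzzling classes are those of pseudo-Levi type, such as $G_2/SL_3$ and $G_2/SO_4$. These two are rigid, and their stabilizers have no counterparts among Hopf subalgebras of $U_q(\g)$.

The same classes label rigid surface operators in gauge theory. Gukov and Witten argued that $S$-duality must mix them with unipotent classes of the Langlands dual group \cite{GW}. They matched many examples for classical groups but found no general rule. In fact, the numbers of rigid classes on the two sides need not agree \cite{Wy}.

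In this paper we prove such a duality for all simple groups, with quantized classes in place of classical ones. It comes from a symmetry of the category of quantum Harish-Chandra bimodules, whose module categories are the surface operators of the Betti form of the Kapustin--Witten theory \cite{KW,BBJ}. We let the central character vary holomorphically and obtain a bicategory $\Hc(\g,\tau)$. The main result, Theorem \ref{main}, is the following.

\medskip
{\em The bicategories $\Hc(\g,\tau)$ and $\Hc(\g',\tau')$ are Morita equivalent if and only if $(\g',\tau')$ is obtained from $(\g,\tau)$ by the transformations
$$
(\g,\tau)\mapsto(\g,\tau\pm1),\qquad (\g,\tau)\mapsto\Bigl(\g^\vee,-\frac1{d\tau}\Bigr).
$$}

The mechanism is easy to describe. A highest weight $\la$ enters the theory through $q^{2\la}$, so it is defined modulo $\tau^{-1}Q^\vee$, where $Q^\vee$ is the coroot lattice. Tensoring with finite dimensional modules shifts $\la$ by the root lattice $Q$. The theorem says that only the sum of these two lattices matters. Interchanging them turns the point $t$ of the torus, which labels a semisimple class, into a non-integral infinitesimal character $\log t/2\pi i$ for $\g^\vee$.

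The matching of integral Weyl groups behind this picture is elementary. It also underlies the de Rham duality for affine Hecke categories \cite{CDR,DLYZ}. Two further things are needed here. The comparison must be holomorphic in $\la$. It must also cover weights whose stabilizers are not generated by reflections, where the tensor structures could a priori differ by a $3$-cocycle. Both are provided by a monoidal Whittaker functor, which we construct for all $q$ with $0<|q|<1$.

The plan of proof follows the classical theory of Bernstein--Gelfand and Soergel \cite{BG,So}, in the Whittaker form of Backelin and Bezrukavnikov--Finkelberg \cite{Ba,BF}. We use Sevostyanov's twisted generators \cite{Se} and the idea of complex powers from \cite{MFF}. A description of quantum Harish-Chandra bimodules by Soergel bimodules is part of the quantum Satake programme \cite{CK}; see \cite{ET} for type $A$ and \cite{Vu} for roots of unity. The transformation of $q$ is that of Faddeev's modular double \cite{Fa}. The role of the curve $\C^\times/q^{\Z}$ is familiar from \cite{BaG}, and our sheaves on an abelian variety resemble the elliptic Hecke algebras of \cite{GKV}. Recent work on quantum geometric Langlands \cite{Bo,OA} concerns sheaves on $\mathrm{Bun}_G$ of a curve. To our knowledge, the duality between two quantum groups proved here is new.

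We take $G$ simply connected and use modules with weights in $Q$. This is the setting of conjugacy classes, and it loses nothing for $G_2$, $F_4$ and $E_8$. We do not treat other global forms or the case $|q|=1$.

The material is arranged as follows. Section \ref{secGeom} describes the parameter space and Soergel sheaves on it. Section \ref{secQG} introduces the quantum group and its holomorphic bimodules. The duality is derived in Section \ref{secDual} from a comparison theorem, and is applied to conjugacy classes in Section \ref{secQCC}. The last three sections prove the comparison theorem. A determinant formula is placed in the Appendix.

The following conventions are in force.
\begin{itemize}
\item We write $q^z=e^{\pi i\tau z}$ and $[z]_q=(q^z-q^{-z})/(q-q^{-1})$.
\item Highest weights are shifted: $M(\la)$ is the Verma module of highest weight $\la-\rho$, with generator $v_\la$.
\item $\Oc_a$ is the ring of holomorphic germs at a point $a$, with maximal ideal $\m_a$ and residue field $\C_a$. A summand is always a direct summand.
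\end{itemize}

\section{The parameter space and Soergel sheaves}
\label{secGeom}

\subsection{The double affine Weyl group}

Let $\h$ be the dual of a Cartan subalgebra of $\g$, and let $\h_\R$ be the real span of the root system $R\subset\h$. Normalize the inner product so that short roots have square length $2$. Put $d_\bt=(\bt,\bt)/2$, $\bt^\vee=\bt/d_\bt$ and $d=\max d_\bt$. Let $\al_i$ be the simple roots, $\omega_i$ the fundamental weights, $P$ the weight lattice and $W$ the Weyl group. The Langlands dual $\g^\vee$ has the root system $\sqrt d\,R^\vee$ in the same space.

Fix $\tau$ in the upper half plane. Every $\la\in\h$ is uniquely written as $\la=\la_1+\tau^{-1}\la_2$ with $\la_1,\la_2\in\h_\R$. Set
$$
\Lambda=Q+\tau^{-1}Q^\vee,\qquad \Gamma=W\ltimes\Lambda,\qquad \hat W=W\ltimes\tau^{-1}Q^\vee,
$$
$$
\X=\h/\Gamma,\qquad B=\h/\hat W,\qquad \Ac=\h/\Lambda .
$$
The group $\Gamma$ acts properly discontinuously. The manifold $B$ is an affine space, and $\Ac$ is an abelian variety.

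Call $(\g',\tau')$ {\em related} to $(\g,\tau)$ if either $\g'=\g$ and $\tau'\in\Gamma_0(d)\tau$, or $\g'=\g^\vee$ and $\tau'\in\Gamma_0(d)(-1/d\tau)$. Here $\Gamma_0(d)\subset SL_2(\Z)$ consists of matrices whose lower left entry is divisible by $d$. For $d\leqslant3$ it is generated by $\pm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\d&1\end{smallmatrix}\right)$. So this is the relation generated by the transformations in the Introduction.

\begin{lemma}
\label{lattice}
The groups $\Gamma$ and $\Gamma'$ of two pairs are conjugate by a complex affine isomorphism if and only if the pairs are related. In that case $\Lambda=c\Lambda'$ for some $c\in\C^\times$.
\end{lemma}
\begin{proof}
For the pair $(\g^\vee,-1/d\tau)$ one has
\begin{equation}
\label{S}
\Lambda'=\sqrt d\,Q^\vee+\sqrt d\,\tau Q=\sqrt d\,\tau\Lambda .
\end{equation}
The linear part of a conjugating map carries $W'$ to $W$, so it is a scalar multiple of a real isometry. We may therefore assume that $W'=W$ and $\Lambda=c\Lambda'$. Then $R'$ is $R$ or $\sqrt d\,R^\vee$, and by (\ref{S}) it remains to consider $R'=R$.

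The lattice $\Lambda$ is the sum of its intersections $(\Z+(d_\bt\tau)^{-1}\Z)\bt$ with the root lines. Put $c'=c\tau/\tau'$. Then $\Lambda=c\Lambda'$ means that
$$
c'(\Z+\tau'\Z)=\Z+\tau\Z,\qquad c'(\Z+d\tau'\Z)=\Z+d\tau\Z .
$$
Such $c'$ exists exactly when $\tau'\in\Gamma_0(d)\tau$.
\end{proof}

The stabilizer $\Gamma_\la$ of a point is finite. Its reflections have linear parts $s_\bt$, where $\bt$ runs over the root system
$$
R_\la=\{\bt\in R:\ (\la_1,\bt^\vee)\in\Z,\ (\la_2,\bt)\in\Z\}.
$$
They generate a normal subgroup $W_\la\subset\Gamma_\la$, which may be proper. The stabilizer of $\la$ in $\hat W$ is generated by the reflections with $\bt\in R_\la$ and $(\la_1,\bt)=0$.

\subsection{Soergel sheaves}

A {\em framed point} is a pair $(\la,R^+_\la)$, where $R_\la^+$ is a positive system in $R_\la$. We regard it as a set of rays, which makes sense for $R$ and $R^\vee$ at once. We use the following quotients of $\h$, called {\em charts}.
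\begin{itemize}
\item The manifold $B$. A {\em framing} of $a\in B$ is a framed point over $a$ with $(\la_1,\bt)\geqslant0$ for all $\bt\in R^+_\la$.
\item The manifold $B'$ of any related pair, with its own framings, transported by the scalar $c$ of Lemma \ref{lattice}.
\item The variety $\Ac$. Here the framings are given by $R_\la^+=R_\la\cap R^+$.
\end{itemize}
In each chart the framings of a point form one orbit of the covering group. The stabilizer of $\la$ in that group is a standard parabolic subgroup of $W_\la$. The point is called {\em regular} if this stabilizer is trivial. Every point of $\X$ has a regular point over it in every chart. If $\xi$ is close to $\la$, then all mirrors through $\xi$ pass through $\la$. Hence
\begin{equation}
\label{open}
\text{if $(\la,R_\la^+)$ is a framing, then so is $(\xi,R_\xi\cap R_\la^+)$.}
\end{equation}

For a simple reflection $s\in W_\la$ put $\Theta_s=\Oc_\la\tp_{\Oc_\la^s}\Oc_\la$. For $\gm\in\Gamma$ let $\Oc_\gm$ be the right module $\Oc_\la$, on which $f\in\Oc_{\gm\la}$ acts from the left by $f\circ\gm$. Let $a$ and $b$ be points of two charts, and let $(\la,R_\la^+)$ be a framing of $b$. A {\em Soergel germ} at $(a,b)$ is a summand of a finite sum of $(\Oc_a,\Oc_b)$-bimodules of the form
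$$
\Oc_\gm\tp\Theta_{s_1}\tp\cdots\tp\Theta_{s_k},
$$
where $\gm$ carries $(\la,R^+_\la)$ to a framing of $a$. This does not depend on the choice of framing. Soergel germs are closed under tensor product, because $\Oc_\la\tp_{\Oc_b}\Oc_\la$ is a summand of a product of the $\Theta_s$ \cite{So,Wi}.

Let $D$ and $D'$ be open subsets of charts. A {\em Soergel sheaf} on $D\times D'$ is a coherent analytic sheaf whose support is proper over both factors and whose stalks are Soergel germs. The support then lies in $D\times_\X D'$ and is finite over both factors. By Weierstrass division, a stalk is determined by its bimodule structure. The convolution $p_{13*}(p_{12}^*X\tp p_{23}^*Y)$ has stalks $\bigoplus_bX_{a,b}\tp_{\Oc_b}Y_{b,c}$.

We obtain a bicategory $\Sc$, whose objects are open subsets of charts and whose $1$-morphisms are Soergel sheaves. Let $\Sc(C)$ be its full part on the open subsets of one chart $C$. We call $\Sc(\Ac)$ the {\em elliptic Hecke category}. It contains the line bundles on the diagonal of $\Ac\times\Ac$ and the structure sheaves of $\Ac\times_{\Ac/s_i}\Ac$.

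An object $D$ of a linear bicategory is a {\em retract} of $D'$ if there are $1$-morphisms $f\colon D'\to D$ and $g\colon D\to D'$ such that $1_D$ is a summand of $fg$. The next definition is the sheaf version of the usual notion of Morita equivalence, cf.\ \cite{Mu,GJF}.

\begin{definition}
\label{Morita}
Consider two bicategories whose objects are the open subsets of manifolds $C$ and $C'$ over $\X$. A Morita equivalence between them is a bicategory that contains both as full parts and has the following properties.
\begin{enumerate}
\item It is linear over the holomorphic functions on $\X$, and its morphisms can be restricted to, and glued from, preimages of open subsets of $\X$.
\item Each point of $\X$ has a basis of neighbourhoods $\Omega$ such that every connected component of the preimage of $\Omega$ in $C$ is a retract of a component of its preimage in $C'$, and conversely.
\end{enumerate}
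If the two bicategories are given over different bases, we allow any biholomorphic identification of the bases.
\end{definition}

\begin{propn}
\label{charts}
For any two charts, $\Sc$ is a Morita equivalence between $\Sc(C)$ and $\Sc(C')$. Regular points of $C$ and $C'$ over the same point of $\X$ have neighbourhoods that are equivalent in $\Sc$.
\end{propn}
\begin{proof}
The first property is clear. Let $\Omega$ be the image of a ball so small that its $\Gamma$-translates are equal or disjoint. A component $D\subset C$ over $\Omega$ is the image of one such translate, centred at a framing $(\la,R^+_\la)$. Choose a regular point of $C'$ over the image of $\la$, and let $D'$ be its component. Since $W_\la$ is transitive on positive systems, some $\gm\in\Gamma$ carries a framing of this point to $(\la,R_\la^+)$.

The element $\gm$ induces a finite map $\pi\colon D'\to D$. By (\ref{open}), the structure sheaves $f$ and $g$ of its graph and of the transposed graph are Soergel sheaves. The product $fg$ is $\pi_*\Oc_{D'}$ on the diagonal, which has $\Oc_D$ as a summand. If the centre of $D$ is regular, then $\pi$ is an isomorphism.
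\end{proof}

\section{Quantized universal enveloping algebra}
\label{secQG}

Let $U=U_q(\g)$ be the quantum group with generators $E_i$, $F_i$ and $K_\mu$, $\mu\in P$, in the conventions of \cite{Ja1}. Thus $K_\mu E_iK_{-\mu}=q^{(\mu,\al_i)}E_i$ and
$$
\Delta(E_i)=E_i\tp1+K_{\al_i}\tp E_i,\qquad \Delta(F_i)=F_i\tp K_{-\al_i}+1\tp F_i .
$$
We put $d_i=d_{\al_i}$, $q_i=q^{d_i}$ and $q_\bt=q^{d_\bt}$. The subalgebra $F=\C_q[G]\subset U$ is the locally finite part of the adjoint action.

A {\em regular function} of $\la$ is a linear combination of the functions $q^{(\mu,\la)}$, $\mu\in P$. They form the coordinate ring $\tilde S$ of a torus. The words ``rational'', ``generic'' and ``dense'' refer to this torus. The subring $S$ spanned by the $q^{2(\mu,\la)}$ is the coordinate ring of the maximal torus $T=\h/\tau^{-1}Q^\vee$ of $G$.

The centre $Z$ of $U$ acts on $M(\la)$ by a character $\chi_\la$. This identifies $Z$ with $S^W$, and $\mathrm{Spec}\,Z$ with $B$; see \cite{Ja1,VY}. We freely use the elementary properties of category $\Oc$, such as finite length and the basic facts on Verma flags. Their proofs in \cite{Hu} apply to $U$.

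Let $\Fin$ be the category of finite dimensional modules with weights in $Q$. For $V\in\Fin$, the space $V\tp U$ is a $U$-bimodule, with the left action through $\Delta$ and the right action by multiplication. These {\em free Harish-Chandra bimodules} form a rigid monoidal category. It acts on $U$-modules by $(V\tp U)\tp_UN=V\tp N$. Put
$$
H(V)=\Hom(U,V\tp U)=(V\tp F)^{\mathrm{inv}} .
$$
By rigidity every space of morphisms is of this form. So this is also the category of free equivariant $F$-modules used in \cite{BBJ}.

For $\phi\in H(V)$, let $e_\phi(\la)\in V[0]$ be the coefficient of $v_\la$ in $\phi(v_\la)\in V\tp M(\la)$. It is a regular function. In the Appendix we recall the following determinant of Joseph and Letzter.

\begin{propn}
\label{PRV}
Let $n=\dim V[0]$. There are $\phi_1,\ldots,\phi_n\in H(V)$ such that $\det(e_{\phi_1},\ldots,e_{\phi_n})$ is a non-zero multiple of
$$
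\delta_V(\la)=\prod_{\bt\in R^+}\prod_{j\geqslant1}\bigl[(\la,\bt^\vee)-j\bigr]_{q_\bt}^{\dim V[j\bt]} .
$$
\end{propn}

\subsection{Holomorphic bimodules}

The algebra $Z\tp Z$ acts on $V\tp U$. This gives a sheaf of $U$-bimodules
$$
(V\tp U)^{\mathrm{an}}=\Oc_{B\times B}\tp_{Z\tp Z}(V\tp U)
$$
on $B\times B$. Let $D,D'\subset B$ be open. A {\em holomorphic Harish-Chandra bimodule} on $D\times D'$ is a sheaf of modules over $\Oc\tp_{Z\tp Z}(U\tp U^{\mathrm{op}})$ that is locally a summand of some $(V\tp U)^{\mathrm{an}}$ and has support proper over both factors. Thus we consider projective bimodules only.

Such sheaves are composed by convolution, with the tensor product taken over $U$. They form a bicategory $\Hc(\g,\tau)$, whose objects are the open subsets of $B$. By flatness, the sheaf of morphisms from $(V\tp U)^{\mathrm{an}}$ to $(V'\tp U)^{\mathrm{an}}$ is $\Oc\tp_{Z\tp Z}\Hom(V\tp U,V'\tp U)$. Hence $\Hc(\g,\tau)$ is obtained from free bimodules by extending scalars, splitting idempotents locally, and gluing.

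\section{The duality theorem}
\label{secDual}

The three parts of the following comparison theorem are proved in Sections \ref{secWh}, \ref{secFF} and \ref{secLoc}, respectively.

\begin{thm}
\label{compare}
There is a monoidal functor $V\tp U\mapsto\kappa(V)$ from free Harish-Chandra bimodules to $Z$-bimodules, linear over $Z\tp Z$, with the following properties.
\begin{enumerate}
\item The right $Z$-module $\kappa(V)$ is projective of rank $\dim V$. After extension of the right scalars to rational functions of $\la$, it becomes $\bigoplus_\nu V[\nu]$, where $Z$ acts from the left on the summand $V[\nu]$ by $\chi_{\la+\nu}$.
\item The functor is fully faithful.
\item For $a,b\in B$, the summands of the analytic stalks $\kappa(V)_{a,b}$, $V\in\Fin$, are exactly the Soergel germs at $(a,b)$.
\end{enumerate}
\end{thm}

We call the summands in part 1 the {\em generic constituents} of $\kappa(V)$.

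\begin{thm}
\label{main}
The bicategory $\Hc(\g,\tau)$ is equivalent to $\Sc(B)$, and it is Morita equivalent to the elliptic Hecke category $\Sc(\Ac)$. The bicategories $\Hc(\g,\tau)$ and $\Hc(\g',\tau')$ are Morita equivalent if and only if the pairs are related. In particular, $\Hc(\g,\tau)$ is Morita equivalent to $\Hc(\g^\vee,-1/d\tau)$.
\end{thm}
\begin{proof}
The functor $\kappa$ is monoidal and identifies the sheaves of morphisms. So it identifies $\Hc(\g,\tau)$ with the coherent sheaves that are locally summands of some $\kappa(V)^{\mathrm{an}}$ and have proper support. For a coherent sheaf, being locally such a summand can be checked on stalks. Hence $\Hc(\g,\tau)\simeq\Sc(B)$, by part 3 of Theorem \ref{compare}. Proposition \ref{charts} now gives the Morita equivalences with $\Sc(\Ac)$ and with all related pairs.

Conversely, suppose we have a Morita equivalence over $\X=\X'$. Let $x\in\X$ be the image of a point $\la$ with $\Gamma_\la=\{1,s\}$, where $s$ is a reflection. We claim that $x$ is also the image of a point with a non-trivial stabilizer in $\Gamma'$.

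Assume it is not. We may choose $\la$ so that its image $a\in B$ is regular. Take a small $\Omega\ni x$ as in Definition \ref{Morita}. The component $D\ni a$ is a retract of a component $D'\subset B'$, via some $f$ and $g$. The set $D'$ maps injectively to $\Omega$, so its $1$-endomorphisms are vector bundles on the diagonal.

Let $\Theta$ be the structure sheaf of $D\times_\Omega D$. It is a summand of $fg\,\Theta fg$, so the vector bundle $E=g\Theta f$ is not zero. Then $1_{D'}$ is a summand of $EE^*$, and $1_D$ is a summand of $(fg)\,\Theta\,(fE^*g)$. But every Soergel germ at $(a,a)$ is a sum of copies of $\Oc_\la$ and $\Theta_s$. So the stalk of this product is a sum of copies of the indecomposable germ $\Theta_s$. This contradiction proves the claim.

By the claim and its symmetric version, the coverings $\h\to\X$ and $\h'\to\X$ have the same branch divisor. Remove from $\X$ a suitable analytic subset of codimension at least two. Over the rest, both coverings are simply connected and have ramification index two along the same smooth divisor. So both are the universal orbifold covering, and they are isomorphic.

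By Hartogs' theorem the isomorphism extends to a biholomorphism $\h'\to\h$ that conjugates $\Gamma'$ to $\Gamma$. It carries $\Lambda'$ to $\Lambda$, since the lattice is the set of elements with finitely many conjugates. Its derivative is therefore periodic, hence constant. Lemma \ref{lattice} completes the proof.
\end{proof}

\section{Duality of quantum conjugacy classes}
\label{secQCC}

\subsection{Invariant ideals}

For $a\in B$ let $F_a$ be the quotient of $F$ by the ideal generated by the kernel of the central character $a$. An ideal is called {\em invariant} if it is two-sided and stable under the adjoint action.

\begin{propn}
\label{ideals}
\begin{enumerate}
\item Let $(\g',\tau')$ be related to $(\g,\tau)$, and let $a\in B$ and $a'\in B'$ be regular points over the same point of $\X$. Then the lattices of invariant ideals of $F_a$ and $F'_{a'}$ are isomorphic.
\item The algebra $F_a$ has a unique maximal invariant ideal $I_a$. If $a$ is regular and $\la$ lies over $a$, then
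\begin{equation}
\label{mult}
\dim\Hom_U(V,F_a/I_a)=\sum_{w\in W_\la}\det(w)\dim V[w\la_1-\la_1],
\end{equation}
where $w$ acts by its linear part.
\end{enumerate}
\end{propn}
\begin{proof}
An invariant subspace $I\subset F_a$ is determined by the subspaces $(V\tp I)^{\mathrm{inv}}$ of $H(V)\tp_Z\C_a$. Composition with morphisms of free bimodules multiplies coefficients on the left by elements of $F$. So these subspaces are stable under composition if and only if $I$ is a left ideal. An invariant left ideal of $F$ is two-sided.

By Theorem \ref{compare}, invariant ideals thus correspond to subfunctors of $X\mapsto\Hom(\Oc_a,X)\tp\C_a$ on the category of Soergel germs at $(a,a)$. By Proposition \ref{charts}, this monoidal category is equivalent to the one at $(a',a')$. This proves part 1.

The ring $\End(\Oc_a)$ is local. So there is a unique maximal proper subfunctor, formed by the morphisms that are not split. Hence $V^*$ occurs in $F_a/I_a$ as many times as $\Oc_a$ occurs as a summand of $\kappa(V)_{a,a}$.

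An indecomposable germ is the product of some $\Oc_\gm$ and an indecomposable Soergel bimodule for $W_\la$. The generic constituents of the latter are given by a Kazhdan--Lusztig basis element \cite{So,EW}. The sign character kills all these elements except the unit. So the number of unit summands is the alternating sum of the multiplicities of $\Oc_w$, $w\in W_\la$, among the generic constituents.

For $\xi$ near $\la$ and $w\in W_\la$ we have $\chi_{w\xi}=\chi_{\xi+w^{-1}\la_1-\la_1}$. Therefore the multiplicity of $\Oc_w$ is $\dim V[w^{-1}\la_1-\la_1]$. The resulting sum is the same for $V$ and $V^*$.
\end{proof}

In the situation of part 1 with $(\g',\tau')=(\g^\vee,-1/d\tau)$, we call the algebras $F_a/I_a$ and $F'_{a'}/I_{a'}$ {\em dual}. By (\ref{S}), and up to the normalization of the inner product, duality acts on parameters by
$$
(\la_1,\la_2)\mapsto(\la_2,-\la_1).
$$

\subsection{Semisimple classes}

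Let $t=\exp(2\pi iy)\in G$ with $y\in\h_\R$. This covers all elements of finite order, and hence all rigid semisimple classes. Let $O_t=G/K$ be the class of $t$. The roots of $K$ are $R_K=\{\bt:(y,\bt)\in\Z\}$. Let $\rho_K$ be the half-sum of the positive ones.

Choose $\nu\in\h_\R$ such that $(\nu,\bt^\vee)$ is a positive integer for all positive $\bt\in R_K$. Let $E_\nu$ be the simple module over the Lie algebra of $K$ with highest weight $\nu-\rho_K$. The point $a\in B$ under $\la=\nu+\tau^{-1}y$ is regular, and $q^{2\la}=tq^{2\nu}$. Put
$$
\C_q[O_t,\nu]=F_a/I_a,\qquad \C_q[O_t]=\C_q[O_t,\rho_K].
$$

Adding an element of $Q^\vee$ to $y$, we may assume that $(y,\bt)\neq0$ for all roots $\bt$. We regard $y$ as a regular weight of $\g^\vee$. Let $J(y)$ be the maximal ideal of the classical enveloping algebra $U(\g^\vee)$ with this infinitesimal character.

\begin{thm}
\label{classes}
\begin{enumerate}
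\item The algebra $\C_q[O_t,\nu]$ has the same multiplicities as the space of sections of the bundle $G\times_K\End(E_\nu)$. In particular, $\C_q[O_t]$ has the multiplicities of $\C[O_t]$.
\item Suppose that $\nu\in Q$. Then $\C_q[O_t,\nu]$ is dual to the algebra $F'_{a'}/I_{a'}$, where $a'$ is the central character of the weight $y$. This algebra has the same multiplicities as $U(\g^\vee)/J(y)$. The associated variety of $J(y)$ is the closure of a nilpotent orbit of dimension $\dim O_t$.
\end{enumerate}
\end{thm}
\begin{proof}
We have $R_\la=R_K$. By the Weyl character formula for $K$, the sum (\ref{mult}) equals $\dim\Hom_K(V,\End E_\nu)$. Part 1 follows by Frobenius reciprocity.

If $\nu\in Q$, then $\la$ and $\tau^{-1}y$ have the same image in $\X$. By (\ref{S}), the latter point is the weight $y$ of $\g^\vee$. For a module $V'$ of the dual quantum group, (\ref{mult}) becomes
$$
\sum_{w\in W_K}\det(w)\dim V'[wy-y],
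$$
and $W_K$ is the integral Weyl group of $y$. This is the classical multiplicity formula for the maximal ideal with a regular infinitesimal character. The Gelfand--Kirillov dimension of $U(\g^\vee)/J(y)$ is $|R|-|R_K|=\dim O_t$; see \cite{Ja2} for both facts. The associated variety is an orbit closure by \cite{Jo1}.
\end{proof}

Any invariant quotient of $F_a$ maps onto $F_a/I_a$. So $\C_q[O_t]$ is the only invariant quotient with this central character and with the classical multiplicities. The quantizations of \cite{BMO,M} have the same central character, so they coincide with $\C_q[O_t]$ whenever they have those multiplicities.

Part 2 applies to $\C_q[O_t]$ itself when $\rho_K\in Q$. Otherwise the dual of $\C_q[O_t]$ has a non-trivial semisimple part. Thus the duality needs the discrete parameter $\la_1\bmod Q$, which a classical conjugacy class does not record.

\subsection{The group $G_2$}

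Let $\al_1$ be the short simple root and $\al_2$ the long one. For both pseudo-Levi classes we have $\rho_K\in Q$, so Theorem \ref{classes} gives the following table.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$O_t$ & $(y,\al_1),\ (y,\al_2)$ & $\rho_K$ & dual nilpotent orbit\\
\hline
$G_2/SL_3$ & $1/3,\ 1$ & $3\al_1+2\al_2$ & $A_1$, of dimension $6$\\
$G_2/SO_4$ & $1/2,\ 1/2$ & $2\al_1+\al_2$ & $\tilde A_1$, of dimension $8$\\
\hline
\end{tabular}
\end{center}
In the first row $J(y)$ is the Joseph ideal \cite{Jo2}. So the quantum $6$-sphere is dual to the $q$-analogue of the Joseph ideal.

There are six points of $\X$ at which $R_\la$ has rank two. One is the origin, one has $R_\la$ equal to the long roots, one has $R_\la$ equal to the short roots, and three have $R_\la$ of type $A_1\times A_1$. The table accounts for two dual pairs, and the origin is self-dual. The remaining point corresponds to $\C_q[G_2/SO_4,\nu]$ with $\nu\notin Q$, and it is self-dual as well.

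\section{Whittaker coinvariants of $V\tp M(\la)$}
\label{secWh}

In this section we construct the functor $\kappa$ and prove part 1 of Theorem \ref{compare}.

\subsection{Twisted generators}

Following \cite{Se}, put
$$
\zeta_i=\sum_{j>i}(\al_i,\al_j^\vee)\,\omega_j,\qquad f_i=F_iK_{\zeta_i}.
$$
The elements $f_i$ generate a subalgebra $\tilde U^-$, which can replace $U^-$ in the triangular decomposition. Its defining relations are
$$
\sum_{k+l=1-a_{ij}}(-1)^l\genfrac{[}{]}{0pt}{}{1-a_{ij}}{l}_{q_i}q^{k(\zeta_i,\al_j)+l(\zeta_j,\al_i)}f_i^kf_jf_i^l=0,\qquad i\neq j,
$$
where $a_{ij}=(\al_i^\vee,\al_j)$. We have $(\zeta_i,\al_j)-(\zeta_j,\al_i)=\pm(\al_i,\al_j)$ for $i\neq j$. So the $q$-binomial theorem shows that $f_i\mapsto1$ is a character of $\tilde U^-$. For a $U$-module $N$ put
$$
\Wh(N)=N\Big/\sum_i(f_i-1)N ,
$$
and write $[n]$ for the class of $n$. This functor is right exact. It is exact on modules with a Verma flag, since they are free over $\tilde U^-$.

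Define a linear map $p\colon Q\to P$ by $p(\al_i)=\al_i-\zeta_i$. For $v\in V[\mu]$ and $n\in N$, let $[v,n]\in\Wh(V\tp N)$ be the class of $v\tp K_{p(\mu)}n$. From $\Delta(f_i)=f_i\tp K_{-p(\al_i)}+K_{\zeta_i}\tp f_i$ we get
$$
[v,n]=[f_iv,n]+[g_iv,f_in],\qquad g_i|_{V[\mu]}=q^{(\zeta_i,\mu)+(p(\mu),\al_i)} .
$$
Equivalently,
\begin{equation}
\label{b}
[v,f_in]=[b_iv,n],\qquad b_i=(1-f_i)g_i^{-1}\in\End(V).
\end{equation}

The exponent in $g_i$ is linear in $\mu$. On $\al_j$ it takes the value $2(\al_i,\al_j)$ for $j>i$, the value $2d_i$ for $j=i$, and the value $0$ for $j<i$. Decompose $V$ into $\al_i$-strings. On each string $b_i$ is triangular with distinct diagonal entries. Hence {\em $b_i$ is diagonalizable, with eigenvalues in $q_i^{2\Z}$}. So we may define
$$
\si_i(\la)=b_i^{(\la,\al_i^\vee)}\in\End(V)\tp S .
$$
It acts by $q^{2r(\la,\al_i)}$ on the eigenspace of $b_i$ with eigenvalue $q_i^{2r}$.

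\subsection{Action of the Weyl group}

The module $V\tp M(\la)$ is free over $\tilde U^-$ on $V\tp v_\la$. We identify $V$ with $\Wh(V\tp M(\la))$ by $v\mapsto[v,v_\la]$. A morphism $\phi\colon V\tp U\to V'\tp U$ then acts by a matrix $\phi(\la)$ with entries in $\tilde S$. This applies in particular to the left action of $Z$.

The group $\hat W$ is generated by the reflections $s_{i,k}\la=s_i\la+k\tau^{-1}\al_i^\vee$, $k\in\Z$. Suppose that
\begin{equation}
\label{dense}
(\la,\al_i^\vee)=m+\frac{k}{d_i\tau},\qquad m\in\Z_{\geqslant0}.
\end{equation}
Then $s_{i,k}\la=\la-m\al_i$, and the vector $f_i^mv_\la$ defines an embedding $\iota\colon M(s_{i,k}\la)\to M(\la)$. By (\ref{b}),
\begin{equation}
\label{iota}
\Wh(1_V\tp\iota)=b_i^m=\si_i(\la).
\end{equation}
For fixed $i$ and $k$, the weights (\ref{dense}) are dense, even if $m$ is required to be large.

\begin{lemma}
\label{action}
The formula $(s_ic)(\la)=\si_i(\la)c(s_i\la)$ defines an action of $W$ on $V\tp S$. The matrices $\phi(\la)$ have entries in $S$ and commute with this action. The invariants
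$$
\kappa(V)=(V\tp S)^W
$$
form a projective $Z$-module, and $\kappa(V)\tp_ZS=V\tp S$.
\end{lemma}
\begin{proof}
Clearly $\si_i(\la)\si_i(s_i\la)=1$. Let $\la\in P$ be dominant. By (\ref{iota}), the two sides of a braid relation are induced by two embeddings $M(w\la)\to M(\la)$. They are proportional by the quantum Verma identities \cite[39.3]{Lu}. The factor is $1$, since for $V=\C$ all the $\si_i$ equal $1$. By density the braid relations hold for all $\la$.

Naturality of $\phi$ with respect to $\iota$ gives $\phi(\la)\si_i(\la)=\si_i(\la)\phi(s_{i,k}\la)$ on the set (\ref{dense}), and hence everywhere. The case $k=0$ is the $W$-equivariance. Comparing it with $k=1$ shows that $\phi(\la)$ is periodic under $\tau^{-1}Q^\vee$.

Since $G$ is simply connected, stabilizers of points of $T$ in $W$ are generated by reflections. The fixed points of $s_i$ are given by $q^{2(\la,\al_i)}=1$, and $\si_i(\la)=1$ there. Every reflection is conjugate to some $s_i$. So all stabilizers act trivially on the fibres, and the bundle $V\tp S$ descends to $T/W$ by Kempf's lemma \cite[Theorem 2.3]{DN}.
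\end{proof}

Thus $\kappa$ is a functor to $Z$-bimodules, with $\kappa(V)\tp_Z\C_{\chi_\la}=\Wh(V\tp M(\la))$. For generic $\la$ we have $V\tp M(\la)\simeq\bigoplus_\nu V[\nu]\tp M(\la+\nu)$. This gives the description of the generic constituents.

\subsection{The tensor structure}

Let $N$ be a direct sum of Verma modules. Define an isomorphism
\begin{equation}
\label{J}
J\colon\kappa(V)\tp_Z\Wh(N)\to\Wh(V\tp N),\qquad c\tp[n]\mapsto[c(\la'),n],
\end{equation}
where $n$ is the generator of a summand $M(\la')$. Take $N=V'\tp M(\la)$ with generic $\la$, so that the summands are determined by their central characters. We obtain a rational isomorphism
$$
J(\la)\colon\kappa(V)\tp_Z(V'\tp\tilde S)\dashrightarrow V\tp V'\tp\tilde S .
$$
It is natural with respect to morphisms of free bimodules in both arguments, and it is associative. Both statements are immediate on Verma summands.

\begin{propn}
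The map $J(\la)$ is $\hat W$-equivariant, regular and invertible. Hence it gives $\kappa(V)\tp_Z\kappa(V')\simeq\kappa(V\tp V')$, and $\kappa$ is monoidal.
\end{propn}
\begin{proof}
{\em Equivariance.} Let $\la$ satisfy (\ref{dense}) with large $m$, and let it be general otherwise. Then $V'\tp M(\la)$ and $V'\tp M(s_{i,k}\la)$ split under $Z$ into Verma modules. The map $1\tp\iota$ sends the generator of each summand of the second module to a vector $f_i^{m'}n$. Here $n$ generates a Verma summand $M(\la')$ of the first module, and $\la'-m'\al_i=s_{i,k}\la'$. By (\ref{b}) and the invariance of $c$,
$$
[c(s_{i,k}\la'),f_i^{m'}n]=[\si_i(\la')c(s_i\la'),n]=[c(\la'),n].
$$
So $J$ commutes with the maps induced by $\iota$. Equivariance under $s_{i,k}$ follows from (\ref{iota}) and density.

{\em Regularity.} Poles can only occur where $\chi_{\la+\nu}=\chi_{\la+\nu'}$ for distinct weights $\nu,\nu'$ of $V'$. The divisors in this set are mirrors of $\Gamma$. By equivariance it is enough to consider a divisor on which $(\la,\al_i^\vee)$ is constant.

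We work over the local ring of this divisor. The module $N=V'\tp M(\la)$ splits under $Z$ into summands $N'$. Each of them is filtered by modules $M(\la+\nu)$ with $\nu$ in a single coset of $\Z\al_i$. Let $N^0\subset N'$ be the sum of the weight spaces whose weights lie in the corresponding coset $\la-\rho+\nu+\Z\al_i$. It is a module over the subalgebra $U_i$ generated by $E_i$, $F_i$ and all $K_\mu$. It generates $N'$ over $\tilde U^-$, so it maps onto $\Wh(N')$.

Take $c\in\kappa(V)$ and expand it in an eigenbasis $v_l$ of $b_i$, with eigenvalues $q_i^{2r_l}$. Invariance under $s_i$ means that
$$
c(\la)=\sum_lq^{2r_l(\la,\omega_i)}z_l(\la)\,v_l,\qquad z_l\in S^{s_i}.
$$
Each $z_l$ is the Harish-Chandra image of a central element of $U_i$, which we denote by the same letter. For $n\in N^0$ put
$$
J'(c,n)=\sum_l\bigl[v_l,\ q^{2r_l(\rho,\omega_i)}K_{2r_l\omega_i}z_l\,n\bigr].
$$
This expression has no poles. It equals (\ref{J}) when $n$ is a highest vector. Moreover $J'(c,f_in)=J'(c,n)$, by (\ref{b}) and the relation $K_{2r\omega_i}f_i=q_i^{-2r}f_iK_{2r\omega_i}$. Over the field of fractions, $N^0$ is spanned by the vectors $f_i^jn$ with $n$ highest. Hence $J'(c,n)=J(c\tp[n])$, and $J$ has no pole along the divisor.

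{\em Invertibility.} The regular map $J$ preserves the filtrations induced by a Verma flag of $V'\tp M(\la)$. On the subquotient for $M(\la+\nu)$ it is the evaluation of $\kappa(V)$ at $\la+\nu$. This is an isomorphism by Lemma \ref{action}.
\end{proof}

\section{Morphisms of free bimodules}
\label{secFF}

Call $\la$ {\em minimal} if $\chi_{\la-\nu}\neq\chi_\la$ for every non-empty sum $\nu$ of positive roots. Call it {\em maximal} if $\chi_{\la+\nu}\neq\chi_\la$ for all such $\nu$. Every point of $B$ has lifts of both kinds.

If $\la$ is minimal, then $M(\la)$ is simple. Also $\delta_V(\la)\neq0$, because a vanishing factor of $\delta_V$ would give $\chi_{\la-j\bt}=\chi_\la$. If $\la$ is maximal, then $M(\la)$ is projective in category $\Oc$.

The next proposition contains part 2 of Theorem \ref{compare}.

\begin{propn}
\label{FF}
The functor $\kappa$ is fully faithful, and $H(V)$ is free over $Z$ with basis $\phi_1,\ldots,\phi_n$. For free bimodules $X,Y$ and $b\in B$, the map
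\begin{equation}
\label{fibre}
\Hom(X,Y)\tp_Z\C_b\to\Hom_\C(\kappa X\tp_Z\C_b,\ \kappa Y\tp_Z\C_b)
\end{equation}
is injective. If $\la$ is a maximal lift of $b$, then
\begin{equation}
\label{Ofibre}
\Hom(X,Y)\tp_Z\C_b\simeq\Hom_U\bigl(X\tp_UM(\la),\ Y\tp_UM(\la)\bigr).
\end{equation}
\end{propn}
\begin{proof}
Since $\kappa$ is monoidal and the source category is rigid, we may take $X=U$ and $Y=V\tp U$.

Let $\la$ be a minimal lift of $b$, and let $\phi$ be a non-trivial $\C$-linear combination of the $\phi_l$. By Proposition \ref{PRV}, $\phi$ is not zero on $M(\la)$. So the adjoint morphism $\phi^*\colon V^*\tp U\to U$ maps $V^*\tp M(\la)$ onto the simple module $M(\la)$. As $\Wh$ is right exact, $\kappa(\phi^*)$ is not zero in the fibre at $b$. But $\kappa(\phi^*)$ factors through $1\tp\kappa(\phi)$. Hence $\kappa(\phi)$ is not zero at $b$.

Thus the elements $\kappa(\phi_l)\in\kappa(V)$ are linearly independent in every fibre. They span a summand of rank $n$. This summand lies in the submodule $\{c:zc=cz\ \text{for all}\ z\in Z\}$, which also has rank $n$, by part 1 of Theorem \ref{compare}. So the two coincide, and $\kappa$ is full.

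If $\kappa(\phi)=0$, then $\phi$ vanishes on generic Verma modules. Their annihilators have zero intersection, so $\phi=0$. This proves the first statement and the injectivity of (\ref{fibre}).

The map (\ref{fibre}) factors through the map in (\ref{Ofibre}), so the latter is injective. If $\la$ is maximal, then $\Hom_U(M(\la),V\tp M(\la))$ is the space of weight $\la-\rho$ in the $\chi_\la$-component of $V\tp M(\la)$. Its dimension is $\dim V[0]=n$, and (\ref{Ofibre}) follows.
\end{proof}

\section{Local decomposition of $\kappa(V)$}
\label{secLoc}

It remains to prove part 3 of Theorem \ref{compare}. Let $\Cc(a,b)$ be the category of summands of the stalks $\kappa(V)_{a,b}$. These categories are closed under tensor products. By rigidity they are closed under $X\mapsto\Hom_{\Oc_b}(X,\Oc_b)$. Proposition \ref{FF} remains true for their objects, with $Z$ replaced by $\Oc_b$.

If $b$ is regular and $\la$ is a lift, then $\Oc_b=\Oc_\la$ and
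$$
\bigoplus_a\kappa(V)_{a,b}=\kappa(V)\tp_Z\Oc_b=V\tp\Oc_\la .
$$

\subsection{Translation and wall crossing}

\begin{lemma}
\label{split}
Let $\la$ lie over a regular point, and let $\Sigma$ be a set of weights of $V$. Suppose that $\la_1+\nu'\neq s_\bt(\la_1+\nu)$ for all $\nu\in\Sigma$, all weights $\nu'\notin\Sigma$ of $V$, and all $\bt\in R_\la$. Then the generic constituents indexed by $\Sigma$ form a summand of the bimodule $V\tp\Oc_\la$.
\end{lemma}
\begin{proof}
The projector onto these constituents is holomorphic at $\xi$ unless $\chi_{\xi+\nu}=\chi_{\xi+\nu'}$ for some $\nu\in\Sigma$ and $\nu'\notin\Sigma$. Near $\la$ this locus is a union of fixed sets of non-trivial elements of $\Gamma_\la$. By the hypothesis, none of these elements is a reflection. So the locus has codimension at least two, and the projector extends across it.
\end{proof}

\begin{lemma}
\label{transl}
Let $(\la,R_\la^+)$ be the framing of a regular point $b$. Let $\mu\in Q$ be such that $(\la+\mu,R^+_\la)$ is a framing of a point $a$. Then the translation germ $\Oc_\mu$ belongs to $\Cc(a,b)$, and its transpose belongs to $\Cc(b,a)$.
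\end{lemma}
\begin{proof}
Let $V$ be the simple module with extreme weight $\mu$. For $\bt\in R_\la^+$ put $k=(\la_1+\mu,\bt^\vee)\geqslant0$. If $\la_1+\nu'=s_\bt(\la_1+\mu)$, then $\nu'=\mu-k\bt$ and
$$
(\nu',\nu')-(\mu,\mu)=k\,(\bt,\bt)(\la_1,\bt^\vee).
$$
So either $\nu'=\mu$, or $\nu'$ is not a weight of $V$. Lemma \ref{split} with $\Sigma=\{\mu\}$ gives a summand of rank one, which is $\Oc_\mu$. The transpose is its dual.
\end{proof}

Every element of $\Gamma$ is the product of a translation by $Q$ and an element of $\hat W$. So the lemma provides all the germs $\Oc_\gm$ between regular points. It also provides the restriction and induction germs between any point and a regular one.

\begin{lemma}
\label{wall}
Let $(\la,R_\la^+)$ be the framing of a regular point $b$, and let $s$ be the reflection in a simple root $\bt$ of $R_\la^+$. Then $\Theta_s\in\Cc(b,b)$.
\end{lemma}
\begin{proof}
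By Lemma \ref{transl} we may move $\la$ by $Q$ inside its chamber. We have $(Q,\bt^\vee)=\Z$, unless $\g=\mathfrak{so}_{2r+1}$ with $r\geqslant1$ and $\bt$ is short. In that case $(Q,\bt^\vee)=2\Z$. So there is a translate of $\la$ whose pairing $(\la_1,\bt^\vee)$ is $0$ or $1$, while its pairings with the other simple roots of $R_\la^+$ are large.

If the value $0$ is attained, the stabilizer of this translate in $\hat W$ has order two. Then $\Theta_s$ is the product of the induction and restriction germs from Lemma \ref{transl}.

Otherwise we are in the exceptional case, and we may assume that $(\la_1,\bt^\vee)=1$. Replacing $\la$ by a $W$-conjugate, we also assume that $\bt\in R^+$. Let $V$ be the vector representation. Its weights are $0$ and the short roots, all of multiplicity one. Lemma \ref{split} applies to $\Sigma=\{0,-\bt\}$. It gives a summand $X\in\Cc(b,b)$ with generic constituents $\Oc_\la$ and $\Oc_s$.

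Suppose that $X$ is decomposable. Then the unit is a summand of $X$. So some $\phi\in H(V)\tp_Z\Oc_b$ embeds the simple quotient $L$ of $M(\la)$ into $V\tp L$. A non-zero highest vector of $V\tp L$ has a non-zero component in $V\tp v_\la$, so $e_\phi(\la)\neq0$. However, $e_\phi$ is a multiple of $\delta_V$ by Propositions \ref{PRV} and \ref{FF}, and $\delta_V(\la)=0$. Hence $X$ is indecomposable.

Identify $\Theta_s$ with the ring of pairs in $\Oc_\la\oplus\Oc_\la$ that agree on the mirror of $s$. The ring $\End(X)$ lies between $\Theta_s$ and $\Oc_\la\oplus\Oc_\la$. It is local, and it is free over $\Oc_\la$ by Proposition \ref{FF}. Therefore $\End(X)=\Theta_s$. By (\ref{fibre}), the algebra $\Theta_s\tp\C_b\simeq\C[\varepsilon]/(\varepsilon^2)$ acts faithfully on the two-dimensional fibre of $X$. So $X$ is cyclic over $\Theta_s$, and $X\simeq\Theta_s$.
\end{proof}

These two lemmas show that every Soergel germ at $(a,b)$ lies in $\Cc(a,b)$.

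\subsection{Exhaustion}

\begin{propn}
Every $X\in\Cc(a,b)$ is a Soergel germ.
\end{propn}
\begin{proof}
The unit at any point is a summand of the product of a restriction germ and an induction germ. Multiplying $X$ by these germs on both sides, we reduce to the case of regular $a$ and $b$. Let $\la$ be a maximal lift of $b$. Then $R_\la^+=R_\la\cap R^+$.

An object $Y\in\Cc(a,b)$ is the image of an idempotent in $\End(V\tp U)\tp_Z\Oc_b$. This idempotent cuts out a summand $Y(\la)$ of $V\tp M(\la)$. The module $Y(\la)$ is projective in category $\Oc$ and has a Verma flag. Weight multiplicities of the image of an idempotent are constant in families. So $M(\la+\nu)$ occurs in the flag as many times as $\chi_{\xi+\nu}$ occurs among the generic constituents of $Y$.

Let $L$ be a composition factor of $X(\la)$. It is the simple quotient of some $M(\la')$, where $\la'\in\la+Q$ lies over $a$. Write $\la_1'=w\la_1''$, where $w\in W_\la$ and $\la_1''$ is dominant for $R_\la^+$. Put $\mu=\la_1''-\la_1\in Q$. Choose a reduced word $w^{-1}=s_1\cdots s_k$ and set
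$$
Y=\Oc_\mu\tp\Theta_{s_1}\tp\cdots\tp\Theta_{s_k}.
$$
This is a Soergel germ at $(a,b)$. The Verma factors of $Y(\la)$ are the modules $M(u\la_1''+\tau^{-1}\la_2)$ with $u\leqslant w$ in the Bruhat order of $W_\la$. Among them $M(\la')$ has the lowest highest weight. So $M(\la')$ is a quotient of $Y(\la)$, and hence so is $L$.

The module $X(\la)$ has finite length, and the modules $Y(\la)$ are projective. It follows that $X(\la)$ is a quotient of $Y(\la)$ for some Soergel germ $Y$. Being projective, it is a summand. By (\ref{Ofibre}), the inclusion and the projection lift to morphisms $X\to Y\to X$. Their composition is the identity on $\Wh(X(\la))=X\tp_{\Oc_b}\C_b$. So it is invertible by Nakayama's lemma, and $X$ is a summand of $Y$.
\end{proof}

This completes the proof of Theorem \ref{compare}.

\appendix
\section{Appendix}
\subsection{The determinant $\delta_V$}

Proposition \ref{PRV} is due to Joseph and Letzter for generic $q$ \cite{JL}; see also \cite{VY}. We give the argument, since we need it for every $q$ that is not a root of unity. It rests on three standard facts. Let $V[0]_{i,k}$ be the part of $V[0]$ that lies in the $(2k+1)$-dimensional simple modules of the $i$-th quantum $\mathfrak{sl}_2$.

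\begin{enumerate}
\item For $\phi\in H(V)$, the component of $e_\phi$ in $V[0]_{i,k}$ equals $\prod_{j=1}^k[(\la,\al_i^\vee)-j]_{q_i}$ times an $s_i$-invariant regular function. This is the rank one formula for the dynamical Weyl group on the zero weight space \cite{EV}.

\item Let $\mu=\sum\mu_i\omega_i$ be dominant, and let $v\in V[0]$ satisfy $E_i^{\mu_i+1}v=0$ for all $i$. Then there is $\phi\in H(V)$ such that $e_\phi$ is $q^{-2(\mu,\la)}v$ plus terms with $q^{-2(\nu,\la)}$, $\nu<\mu$.

Indeed, the matrix coefficients of the simple module $V_\mu$ embed equivariantly into $F$. The coefficient of $h\in V_\mu^*$ and $u=\sum u_\nu\in V_\mu$ has Harish-Chandra projection $\sum_\nu h(u_\nu)K_{-2\nu}$ \cite[Chapter 6]{Ja1}. Evaluation on the product of extreme vectors identifies the homomorphisms $V_\mu\tp V_\mu^*\to V$ with the vectors $v$ as above \cite[23.3]{Lu}.

\item The space $V[0]$ has a basis $v_1,\ldots,v_n$ compatible with the kernels of all the powers $E_i^k$. The dual canonical basis is such a basis \cite[Chapter 14]{Lu}.
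\end{enumerate}

For each $v_l$ take the smallest $\mu^{(l)}$ allowed in fact 2, and let $\phi_l$ be the corresponding element. Put $\delta=\det(e_{\phi_1},\ldots,e_{\phi_n})$. Its leading term is a non-zero multiple of $q^{-2(\mu,\la)}$, where $\mu=\sum_l\mu^{(l)}$. We have $\sum_{k\geqslant j}\dim V[0]_{i,k}=\dim V[j\al_i]$. Therefore
$$
\mu=\sum_i\Bigl(\sum_{j\geqslant1}\dim V[j\al_i]\Bigr)\omega_i
=\frac12\sum_{\bt\in R^+}\Bigl(\sum_{j\geqslant1}\dim V[j\bt]\Bigr)\bt .
$$
So $\delta$ and $\delta_V$ have the same leading monomial.

By fact 1, $\delta$ is the product of the factors of $\delta_V$ with $\bt=\al_i$ and an $s_i$-invariant regular function. The remaining factors of $\delta_V$ are permuted by $s_i$. Hence $\delta/\delta_V$ is $W$-invariant. It has no poles along divisors on which some $(\la,\al_i^\vee)$ is constant. Every zero divisor of $\delta_V$ is $W$-conjugate to such a divisor, so $\delta/\delta_V$ is regular. A $W$-invariant regular function with leading monomial $1$ is a constant. This proves Proposition \ref{PRV}.

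\end{document}
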